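\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The isoperimetric problem in non-cyclic spherical space forms]{The isoperimetric problem in spherical space forms with non-cyclic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in all 3-dimensional spherical space forms with non-cyclic fundamental group, apart from thirteen explicit manifolds: the minimizers are balls, tubes around shortest closed geodesics, and their complements. Exceptions do occur. In four of the thirteen manifolds, among them the Poincar\'e homology sphere, every minimizer of nearly half the total volume is bounded by a CMC surface of genus $g\geq2$.
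\end{abstract}

\maketitle

\section{Introduction}

Closed constant mean curvature (CMC) surfaces in the round 3-sphere exist in every genus \cite{L}, and gauge theory has made it possible to compute the area and the enclosed volume of some of them \cite{CHHT,HHT1}. A main reason for wanting these two numbers is the isoperimetric problem. In $\S^3$ itself the minimizers are round spheres, so a surface of higher genus can only win in the presence of symmetry. This leads to the space forms $\S^3/\Gamma$ and to two questions: do surfaces of higher genus ever solve the isoperimetric problem there, and what are the minimizers when they do not?

The known answers concern cyclic groups. Ritor\'e and Ros \cite{RR} proved that an isoperimetric surface in $\S^3/\Gamma$ is a round sphere, a flat torus, or has genus 2 or 3, and they excluded the last case in $\mathbb{RP}^3$. Viana \cite{V} excluded it in the lens spaces of order 3 and, by a compactness argument, in those of sufficiently large order. In flat spaces the same question was studied in \cite{HPRR,Mi}. Higher genus has recently been ruled out in the cubic torus and the cube \cite{OA,DLL}, while numerical computations of the enclosed volume show that it occurs in the hexagonal $T^2\times\R$ \cite{HHT2}. To our knowledge the problem has not been solved for any non-cyclic $\Gamma$, and no spherical space form was known to have a minimizer of higher genus.

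In this paper we treat the non-cyclic groups, that is, the prism, tetrahedral, octahedral and icosahedral manifolds. The main result (Theorem \ref{thm:main}) determines the isoperimetric profile and all minimizers for all but thirteen explicit manifolds, and in particular whenever $|\Gamma|>840$. We then show (Theorem \ref{thm:exc}) that surfaces of higher genus do solve the isoperimetric problem in the smallest member of each of the four families. The other nine manifolds remain undecided.

The difficulty lies at half the total volume. There the conjectured profile has a corner, at which a tube is exchanged for its complement, and the usual differential inequalities allow a surface of genus 2 to round off this corner. Symmetrization along Hopf fibers \cite{MHH} does not exclude this by itself either. The new ingredient is a packing argument on the base of the fibration, which shows that nested sets cannot pass from a tube to the complement of a tube without extra cost.

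The paper is organized as follows: section \ref{sec:pre} recalls the manifolds and the basic properties of the isoperimetric profile. Section \ref{sec:res} states the results and reduces them to half volume, using a comparison method from \cite{BP,HPRR,V}. Section \ref{sec:half} solves the half volume problem. Finally, in section \ref{sec:ex} we construct helicoidal competitors which beat the tubes in four manifolds.

\section{Spherical space forms and their isoperimetric profile}\label{sec:pre}

Throughout, $\Gamma\subset\mathrm{SO}(4)$ is a finite non-cyclic group acting freely on $\S^3$. We write $M=\S^3/\Gamma$ and $V=2\pi^2/|\Gamma|$ for its volume. A tilde denotes the preimage in $\S^3$, and $\S^2$ is the unit sphere.

\subsection{The manifolds}
By the classification of Seifert and Threlfall (see \cite[\S4]{Sc}) we may assume $\Gamma\subset\mathrm U(2)$. Then $\Gamma$ preserves the Hopf fibration and induces a rotation group $G$ of $\S^2$. The scalar matrices in $\Gamma$ form a group of even order $2m$, and $M$ is determined up to isometry by $G$ and $m$:
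\[
\begin{array}{c|c|c|c|c}
M&G&\text{condition}&|\Gamma|&k\\\hline
\mathsf P_{m,n}&\text{dihedral of order }2n\geq4&\gcd(m,n)=1&4mn&2\\
\mathsf T_m&\text{tetrahedral}&m\text{ odd}&24m&4\\
\mathsf O_m&\text{octahedral}&\gcd(m,6)=1&48m&6\\
\mathsf I_m&\text{icosahedral}&\gcd(m,30)=1&120m&12
\end{array}
\]
Here $k$ is the least cardinality of a $G$-orbit. The stabilizer in $\Gamma$ of a great circle is cyclic, and every cyclic subgroup of $\mathrm U(2)$ preserves a Hopf fiber. Hence the shortest closed geodesics of $M$ have length $2\pi k/|\Gamma|=kV/\pi$. The manifold $\mathsf I_1$ is the Poincar\'e homology sphere.

Prism manifolds carry a second fibration, and we will use the one with shorter fibers. Put $N=\max(m,n)$ for $\mathsf P_{m,n}$ and $N=m$ otherwise.

\begin{Lem}\label{lem:fib}
There is a $\Gamma$-invariant Hopf fibration $h\colon\S^3\to\S^2$ such that $\Gamma$ contains the rotation of all fibers by the angle $\pi/N$. All orbits of the induced group $G\subset\mathrm O(3)$ have at least $k$ points. The diameter of $\S^2/G$ is at most $\pi/2$ for $\mathsf P_{m,n}$ and at most $\arccos\frac13$ for $\mathsf T_m$.
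\end{Lem}
\begin{proof}
If $N=m$ we take the standard fibration. In quaternions, the group of $\mathsf P_{m,n}$ is generated by $x\mapsto xe^{i\pi/m}$, $x\mapsto e^{i\pi/n}x$, and by $x\mapsto jx$ for odd $m$ or $x\mapsto jxe^{i\pi/2m}$ for even $m$. If $n>m$ we take $h(x)=\bar xix$. The second generator rotates its fibers by $\pi/n$. On $\S^2$ the first generator is the rotation by $2\pi/m$ about the $i$-axis. The third is minus a rotation about this axis, and is $-\mathrm{Id}$ if $m=1$. So in all cases $G$ fixes no non-zero vector, and in particular no point of $\S^2$.

For $x,y\in\S^2$ the numbers $\xi_g=\langle x,gy\rangle$, $g\in G$, therefore have mean zero, so $\max\xi_g\geq0$. The tetrahedral group is irreducible, so in this case $\xi_g^2$ has mean $\frac13$. Averaging $(1+\xi_g)(\max\xi-\xi_g)\geq0$ gives $\max\xi\geq\frac13$.
\end{proof}

\subsection{Isoperimetric regions}
Let $\cI(v)$ be the least perimeter of a subset of $M$ of volume $v$. It is continuous on $[0,V]$, with $\cI(0)=0$ and $\cI(V-v)=\cI(v)$. For $0<v<V$ the minimum is attained. The boundary $\Sigma$ of a minimizer $\Omega$ is a connected, embedded, real analytic, stable CMC surface, see \cite{Ros}. We denote its area by $A$ and its mean curvature by $H$, with $H=\cot r$ for a ball of radius $r$.

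By \cite{RR} (see also \cite[\S2]{V}), $\Sigma$ has genus at most 3. It is totally umbilic if it has genus 0 and flat if it has genus 1. In genus 2 and 3 its Willmore energy satisfies
\begin{equation}\label{eq:hersch}
(1+H^2)A\leq2\pi .
\end{equation}

Let $f$ be the area of the parallel surfaces of $\Sigma$ as a function of their enclosed volume. Then $f\geq\cI$ near $v$, with equality at $v$. The variation formulas and the Gauss--Bonnet theorem give, at $v$,
\begin{equation}\label{eq:support}
f'=2H,\qquad f''<0,\qquad (f^2)''=-8+\frac{8\pi\chi(\Sigma)}{A},
\end{equation}
see \cite{BP}. A continuous function with a concave upper support function at each point is concave. Thus $\cI$ is concave, it is non-decreasing on $[0,V/2]$, and $\cI'_+(v)\leq2H\leq\cI'_-(v)$. In particular $H\geq0$ if $v<V/2$.

\subsection{Balls and tubes}
A ball of radius $r$ in $\S^3$ has volume $v=\pi(2r-\sin2r)$ and boundary area $\cS(v)=4\pi\sin^2r$. An embedded tube of radius $\rho$ around a closed geodesic of length $\ell$ has volume $\pi\ell\sin^2\rho$ and boundary area $\pi\ell\sin2\rho$. For a shortest closed geodesic this area is
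\[\cT(v)=2\sqrt{v(kV-v)}.\]
We put $\cI_0=\min(\cS,\cT)$ on $[0,V/2]$.

\begin{Lem}\label{lem:model}\
\begin{enumerate}
\item Any metric ball, respectively any tube around a shortest closed geodesic, of volume $v\leq V/2$ has perimeter at most $\cS(v)$, respectively $\cT(v)$. Hence $\cI\leq\cI_0$.
\item There is $v_c\in(0,V/2)$ with $\cS<\cT$ on $(0,v_c)$ and $\cS>\cT$ on $(v_c,V/2]$.
\item If $0<v\leq v_c$ and $A=\cS(v)\leq2\pi$, then $4\sqrt{A(2\pi-A)}<(\cT^2)'(v)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) This is the argument of \cite{MJ}. Let $a(t)$ and $v_0(t)$ be the area and volume of the embedded model of radius $t$, and let $F\in\{\cS,\cT\}$ be its profile. Let $\vartheta(t)$ be the proportion of normal geodesics which minimize distance up to time $t$. It is non-increasing. So the $t$-neighborhood has volume $v\geq\vartheta v_0$ and perimeter at most $\vartheta a$. As $F$ is concave, vanishes at $0$ and increases on $[0,V/2]$, we get $\vartheta a=\vartheta F(v_0)\leq F(\vartheta v_0)\leq F(v)$.

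(2) Let $A=\cS(v)$, $s=\sin r$ and $c=\cos r$. From $v=4\pi\int_0^r\sin^2$ we get
\begin{equation}\label{eq:ball}
\tfrac{4\pi}3s^3\leq v\leq\tfrac{4\pi}{3}s^3/c .
\end{equation}
We have $\cS(v)\leq\cT(v)$ if and only if $v+A^2/4v\leq kV$. The left side tends to $0$ with $v$. Its $v$-derivative is $1+2x\cot r-x^2$ with $x=A/2v$, which is positive when $x<\cot\frac r2$. The latter holds because $2v-A\tan\frac r2$ vanishes at $r=0$ and has $r$-derivative $A/(2\cos^2\frac r2)>0$.

It remains to check $\cS(V/2)>\cT(V/2)$. By \eqref{eq:ball},
\[\frac{\cS(V/2)^3}{V^2}\geq9\pi\Big(1-\big(\tfrac{3V}{8\pi}\big)^{2/3}\Big),\qquad \frac{\cT(V/2)^3}{V^2}=V(2k-1)^{3/2}.\]
For prism manifolds these are $>15$ and $<13$. For the others they are $>22$ and $<19$.

(3) Here $r\leq\pi/4$. From $v\leq v_c$ and \eqref{eq:ball},
\[\tfrac14(\cT^2)'=kV-2v\geq\frac{A^2}{4v}-v\geq\pi s\Big(3c-\frac{4s^2}{3c}\Big)>0.\]
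The square of the last expression exceeds $\pi^2s^2(9-17s^2)>\pi^2s^2(8-16s^2)=A(2\pi-A)$.
\end{proof}

\begin{Lem}\label{lem:low}
Let $\Omega$ be a minimizer with $v\leq V/2$ and $H\geq0$. If $\Sigma$ has genus $0$, then $\Omega$ is an embedded ball and $\cI(v)=\cS(v)$. If $\Sigma$ has genus $1$, then $\Omega$ is an embedded tube around a shortest closed geodesic and $\cI(v)=\cT(v)$.
\end{Lem}
\begin{proof}
The components of $\wt\Sigma$ are congruent round spheres or congruent product tori. Each of them bounds, on the side of $\wt\Omega$, a ball or solid torus $U$, of volume at most $\pi^2$ because $H\geq0$. Another component inside $U$ would bound a proper subset of $U$, although both of its sides have volume at least that of $U$. So $U$ is a component of $\wt\Omega$, and $\Omega$ is the quotient of $U$ by its stabilizer. For a ball the stabilizer is trivial. For a solid torus $\Omega$ is a tube around a closed geodesic of some length $\ell$, and $A^2=4v(\pi\ell-v)$. Then $\cI\leq\cT$ forces $\pi\ell=kV$.
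\end{proof}

\section{The isoperimetric regions}\label{sec:res}

\begin{The}\label{thm:main}
Let $M$ be a spherical space form with non-cyclic fundamental group which is not one of
\begin{equation}\label{eq:list}
\mathsf P_{1,2},\ \mathsf P_{1,3},\ \mathsf P_{2,3},\ \mathsf P_{3,2},\quad \mathsf T_1,\ \mathsf T_3,\ \mathsf T_5,\ \mathsf T_7,\ \mathsf T_9,\quad \mathsf O_1,\ \mathsf O_5,\quad \mathsf I_1,\ \mathsf I_7 .
\end{equation}
Then $\cI=\min(\cS,\cT)$ on $[0,V/2]$. The isoperimetric regions are exactly the balls of volume $v\leq v_c$, the tubes of volume $v_c\leq v\leq V/2$ around shortest closed geodesics, and their complements.
\end{The}

In terms of $\S^3$, a surface which bounds a $\Gamma$-invariant region of volume $\mathcal V\in[|\Gamma|v_c,\pi^2]$ satisfies the sharp inequality $\operatorname{Area}^2\geq4\mathcal V(2\pi^2k-\mathcal V)$.

\begin{The}\label{thm:exc}
Let $M$ be one of $\mathsf P_{1,2}$, $\mathsf T_1$, $\mathsf O_1$, $\mathsf I_1$. Then there is $v_*\in(0,V/2)$ such that every isoperimetric region of volume $v<v_*$ is a ball or a tube, and every isoperimetric region of volume $v\in(v_*,V-v_*)$ is bounded by a CMC surface of genus $2$ or $3$.
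\end{The}

The theorems will be proven in sections \ref{sec:half} and \ref{sec:ex}. The following proposition shows that both are statements about half volume.

\begin{Pro}\label{pro:red}
For every $M$ there is $v_*\in(0,V/2]$ with $\cI=\cI_0$ on $[0,v_*]$ and $\cI<\cI_0$ on $(v_*,V/2]$. Minimizers of volume $v<v_*$ have boundary of genus at most $1$, and those of volume $v\in(v_*,V/2]$ have boundary of genus $2$ or $3$.
\end{Pro}
\begin{proof}
Let $(v_1,v_2)$ be a component of the set $\{v\in(0,V/2):\cI(v)<\cI_0(v)\}$. By Lemma \ref{lem:low} all minimizers with volume in $(v_1,v_2)$ have genus at least 2. Since $(\cT^2)''=-8$, \eqref{eq:support} shows that $\cI^2$ and $D=\cI^2-\cT^2$ are concave on $[v_1,v_2]$. By \eqref{eq:hersch} we have $\cI\leq2\pi$ and
\begin{equation}\label{eq:slope}
(\cI^2)'_+\leq4\sqrt{\cI(2\pi-\cI)}
\end{equation}
on $(v_1,v_2)$. Both inequalities extend to $v_1$, by continuity and concavity. If $v_1=0$ this would give $\cI^2\leq0$, so $v_1>0$.

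We claim that $D(v_2)<0$. If $v_1\geq v_c$, then $D(v_1)=0$ and $D<0$ on $(v_1,v_2)$. If $v_1<v_c$, then $\cI(v_1)=\cS(v_1)$, so $D(v_1)<0$, and $D'_+(v_1)<0$ by \eqref{eq:slope} and Lemma \ref{lem:model}(3). In both cases the claim follows from concavity.

Suppose that $\cI(v_2)=\cI_0(v_2)$. By the claim $\cI(v_2)=\cS(v_2)$. As $\cI\leq\cS$, we get $\cI'_-(v_2)\geq\cS'(v_2)=2\sqrt{4\pi/\cS(v_2)-1}$. But \eqref{eq:slope} and the concavity of $\cI$ give $\cI'_-(v_2)\leq2\sqrt{2\pi/\cS(v_2)-1}$, a contradiction. Hence $\cI(v_2)<\cI_0(v_2)$, which forces $v_2=V/2$. So we can take $v_*=v_1$, or $v_*=V/2$ if there is no such component.

For $v\in(v_*,V/2]$ the genus is at least 2 by Lemma \ref{lem:low}; at $V/2$ we pass to the complement if $H<0$. Now suppose that a minimizer of volume $v<v_*$ has genus at least 2.
\begin{itemize}
\item If $v<v_c$, then $2H=\cS'(v)$ and $(1+H^2)A=4\pi$, contrary to \eqref{eq:hersch}.
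\item If $v=v_c$, then $(\cT^2)'(v)\leq4AH\leq4\sqrt{A(2\pi-A)}$, contrary to Lemma \ref{lem:model}(3).
\item If $v>v_c$, then $f^2$ touches $\cT^2$ from above at $v$, so $(f^2)''\geq-8$, contrary to \eqref{eq:support}.\qedhere
\end{itemize}
\end{proof}

\section{Regions of half volume}\label{sec:half}

\begin{Pro}\label{pro:half}
If $M$ is not in the list \eqref{eq:list}, then every minimizer of volume $V/2$ has boundary of genus at most $1$.
\end{Pro}

Theorem \ref{thm:main} follows. Indeed, Proposition \ref{pro:half} gives $v_*=V/2$ in Proposition \ref{pro:red}, so $\cI=\cI_0$ and all minimizers have genus at most 1. Lemma \ref{lem:low} identifies them, and by Lemma \ref{lem:model}(1) all the listed balls and tubes are minimizers.

The hypothesis says that $N\geq N_0$, where $N_0=4,11,7,11$ for the types $\mathsf P,\mathsf T,\mathsf O,\mathsf I$. For the rest of this section let $\Omega$ be a minimizer of volume $V/2$ whose boundary $\Sigma$ has genus at least 2. We will show that
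\begin{equation}\label{eq:goal}
A>V\sqrt{2k-1}=\cT(V/2),
\end{equation}
which contradicts Lemma \ref{lem:model}(1).

\subsection{Averaging along the fibers}
Let $h$ and $G$ be as in Lemma \ref{lem:fib}. Let $d\omega$ be the area measure of $\S^2$ divided by $4\pi$. A \emph{normalized} area or length on $\S^2$ is one divided by $4\pi$. Let $u(x)\in[0,1]$ be the proportion of the fiber $h^{-1}(x)$ which lies in $\wt\Omega$. Then $u$ is $G$-invariant and has mean $\frac12$.

The next lemma is the Steiner symmetrization of \cite{MHH} in dual form.

\begin{Lem}\label{lem:steiner}
The function $u$ lies in $W^{1,1}(\S^2)$, the set $\{0<u<1\}$ has positive area, and for every Borel function $\zeta\colon\S^2\to[0,1]$
\[\frac{A}{2V}\geq\int_{\S^2}\sqrt{1-\zeta^2}\,|\nabla u|\,d\omega+\frac N\pi\int_{\{0<u<1\}}\zeta\,d\omega .\]
\end{Lem}
\begin{proof}
Split the unit normal of $\wt\Sigma$ into its horizontal and vertical parts $\nu_H$ and $\nu_V$. No component of $\wt\Sigma$ is a torus, so none is a union of fibers. By analyticity $\nu_V\neq0$ almost everywhere. In particular an open set of fibers crosses $\wt\Sigma$ transversally, which gives the second claim.

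Let $\mu_H$ and $\mu_V$ be the images under $h$ of $|\nu_H|\,dA/2\pi^2$ and $|\nu_V|\,dA/2\pi^2$. They are absolutely continuous, because $h|_{\wt\Sigma}$ has Jacobian $4|\nu_V|$. The horizontal lift of a vector field $Y$ on $\S^2$ has length $|Y|/2$ and divergence $(\operatorname{div}Y)\circ h$. So the divergence theorem on $\wt\Omega$ gives $u\in W^{1,1}$ and $2|\nabla u|\,d\omega\leq\mu_H$.

By the area formula $\mu_V=\frac{n(x)}{2\pi}\,d\omega$, where $n(x)$ is the number of points of $\wt\Sigma$ on the fiber over $x$. As $\wt\Omega$ is invariant under the rotation of the fibers by $\pi/N$, we have $n(x)\geq4N$ wherever $0<u(x)<1$. Now integrate $1\geq\sqrt{1-\zeta^2}\,|\nu_H|+\zeta|\nu_V|$ over $\wt\Sigma$, which has area $2\pi^2A/V$.
\end{proof}

\subsection{Nested invariant sets}
Put
\[J(y)=\sqrt{y(k-y)},\qquad y\in[0,1].\]
This is the normalized boundary length of $k$ disjoint equal caps of total normalized area $y$. It is concave and increasing. Fix an angle $r$ by
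\[\tau=\tan\tfrac r2=\sqrt2-1,\quad\sqrt3-\sqrt2,\quad 0.171,\quad 0.1\qquad\text{for the types }\mathsf P,\ \mathsf T,\ \mathsf O,\ \mathsf I .\]
For $\mathsf P$ and $\mathsf T$ this means that $2r$ is the diameter bound of Lemma \ref{lem:fib}. Caps of radius $r$ correspond to $y_*=k\tau^2/(1+\tau^2)<\frac12$. Let $J_*$ be equal to $J$ on $[0,y_*]$ and to its tangent line afterwards:
\[J_*(y)=y\cot r+\tfrac k2\tau\qquad\text{for }y\geq y_* .\]
Then $J_*$ is concave and increasing, and $J_*\geq J$. Direct evaluation gives
\begin{equation}\label{eq:checks}
J_*(\tfrac12)\leq J(\tfrac12)+J(y_*),\qquad J_*(\tfrac12)\leq\tfrac12\sqrt{2k'-1}\quad\text{for }\mathsf O,\mathsf I .
\end{equation}
Here $k'=8$ for $\mathsf O$ and $k'=20$ for $\mathsf I$. In these two cases exactly one $G$-orbit has $k$ points, and all others have at least $k'$.

Let $s(t)$ and $p(t)$ be the normalized area and perimeter of $\{u>t\}$. The isoperimetric inequality on $\S^2/G$ only gives $p\geq\min(J(s),J(1-s))$, which has a corner at $s=\frac12$. Since the sets $\{u>t\}$ are nested, one of the two branches can be improved, and this moves the corner away from $\frac12$.

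\begin{Pro}\label{pro:nested}
After replacing $\Omega$ by its complement if necessary, we have for almost every $t\in(0,1)$
\[p(t)\geq\min\big(J(s(t)),\,J_*(1-s(t))\big).\]
\end{Pro}

We prove this in sections \ref{sec:discs} to \ref{sec:pfnested}, first for an arbitrary smooth $G$-invariant function $u$ and its regular values $t$.

\subsubsection{Discs and types}\label{sec:discs}
Let $\gamma$ be a component of $\{u=t\}$. Its stabilizer preserves $u$, hence each of the two discs bounded by $\gamma$. By uniformization it fixes a point in each of them. So the stabilizer is not all of $G$, and $\gamma$ has a translate disjoint from it. It follows that one of the two discs has area less than $2\pi$. We call it a \emph{disc of level $t$}.

Two different discs, of the same or of different levels, have disjoint boundaries and cannot cover $\S^2$. So they are disjoint or nested. In particular the translates of a disc $U$ are pairwise disjoint. Their number $j$ is the cardinality of the orbit of a point of $U$ fixed by its stabilizer, so $j\geq k$. If they have total normalized area $y$, then by the isoperimetric inequality their normalized length is at least
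\begin{equation}\label{eq:orbit}
\sqrt{y(j-y)}\geq J(y).
\end{equation}

The complement of the maximal closed discs of level $t$ is connected. We say that $t$ is \emph{positive} if $u<t$ there, and \emph{negative} if $u>t$ there. Put $Y(t)=s(t)$ for positive and $Y(t)=1-s(t)$ for negative levels. The maximal discs have total normalized area at least $Y(t)$. As $J$ is increasing and subadditive, their boundaries have normalized length at least $J(Y(t))$. In particular
\begin{equation}\label{eq:basic}
p(t)\geq J(Y(t)).
\end{equation}

\subsubsection{Big discs}
For the types $\mathsf P$ and $\mathsf T$ we call a disc \emph{big} if it contains a closed cap of radius $r$. For $\mathsf O$ and $\mathsf I$ we call it big if $j=k$ and $y\geq y_*$. In the latter case it contains a point of the unique orbit with $k$ points. In all cases:
\begin{itemize}
\item a disc containing a big disc is big;
\item the orbit of a big disc has $y\geq y_*$;
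\item any two big discs intersect after translating one of them by $G$, and are then equal or nested.
\end{itemize}
For $\mathsf P$ and $\mathsf T$ the last property holds because $\S^2/G$ has diameter at most $2r$.

\begin{Lem}\label{lem:big}
If the level $t$ does not have exactly one orbit of big discs and $Y(t)\leq\frac12$, then $p(t)\geq J_*(Y(t))$.
\end{Lem}
\begin{proof}
If there are two or more orbits of big discs, one of them is not maximal. Then $p(t)\geq J(Y)+J(y_*)\geq J_*(Y)$ by \eqref{eq:checks}, because $J_*-J$ is non-decreasing.

Suppose that there is no big disc. The function $J_*(\min(y,\frac12))$ is non-decreasing and subadditive. So it suffices to show that it bounds the normalized length of each orbit of discs from below.

For $\mathsf O$ and $\mathsf I$, either $y\leq y_*$ and \eqref{eq:orbit} applies, or $j\geq k'$. In the second case the length is at least $\sqrt{y(k'-y)}$. This function is concave and increasing, and it is at least $J_*$ at $y_*$ and at $\frac12$ by \eqref{eq:checks}. The bound follows.

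For $\mathsf P$ and $\mathsf T$ we use the spherical Bonnesen inequality (see \cite{Os}), whose proof we recall. Let $U$ have area $a>a_r=2\pi(1-\cos r)$ and boundary length $l$, and let $B_x$ be the cap of radius $r$ around $x$. The kinematic formulas \cite{Sa} read
\[\int\chi(U\cap B_x)\,dx=a\cos r+a_r+l\sin r,\qquad\int\#(\partial U\cap\partial B_x)\,dx=4l\sin r .\]
Neither of $U$ and $B_x$ contains the other, and they do not cover $\S^2$. Hence $\chi(U\cap B_x)\leq\frac12\#(\partial U\cap\partial B_x)$ for almost every $x$, and $l\geq a\cot r+2\pi\tau$. Together with the isoperimetric inequality for $a\leq a_r$, this shows that the orbit of $U$ has normalized length at least $\frac jkJ_*(\frac kjy)$. By concavity this is at least $J_*(y)$.
\end{proof}

\begin{Lem}\label{lem:switch}
A positive level and a negative level cannot both have exactly one orbit of big discs.
\end{Lem}
\begin{proof}
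Let $t$ be positive and $t'$ negative, with big discs $U$ and $U'$. These are maximal in their levels. Some point lies outside all closed discs of both levels, so $t'<t$. We may assume that $U$ and $U'$ are nested and, replacing $u$ by $1-u$ if necessary, that $U'\subset U$.

Just inside $\partial U$ we have $u>t$, while $u=t'<t$ on $\partial U'$. So some component of $\{u=t\}$ inside $U$ separates $\partial U'$ from $\partial U$. Its disc contains $U'$, so it is big, and it is smaller than $U$. This is a second orbit of big discs of level $t$, a contradiction.
\end{proof}

\subsubsection{Proof of Proposition \ref{pro:nested}}\label{sec:pfnested}
Let $u$ be smooth. By Lemma \ref{lem:switch}, after replacing $u$ by $1-u$ if necessary, no negative level has exactly one orbit of big discs. Positive levels satisfy $p\geq J(s)$ by \eqref{eq:basic}. Negative levels satisfy $p\geq J_*(1-s)$ if $s\geq\frac12$ by Lemma \ref{lem:big}, and $p\geq J(1-s)\geq J(s)$ if $s\leq\frac12$.

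For the function $u$ of Lemma \ref{lem:steiner}, consider the smooth invariant functions $u_\varepsilon=e^{\varepsilon\Delta}u$, which converge to $u$ in $W^{1,1}$. For almost every $t$ their superlevel sets converge in measure, so $s_\varepsilon(t)\to s(t)$ and $\liminf p_\varepsilon(t)\geq p(t)$. By the coarea formula $\int p_\varepsilon\to\int p$. Hence $p_\varepsilon\to p$ in $L^1(0,1)$. We choose a sequence $\varepsilon\to0$ along which this convergence holds almost everywhere and the same alternative $u_\varepsilon$ or $1-u_\varepsilon$ occurs, and pass to the limit. \qed

\subsection{A one-dimensional problem}
Problems of the following kind arise in all symmetrization arguments for products, compare \cite{Mi}. For $x\in[-\frac12,\frac12]$ put
\[j(x)=\frac{J(\frac12+x)}{J(\frac12)},\qquad\psi(x)=\min\Big(j(x),\frac{J_*(\frac12-x)}{J(\frac12)}\Big),\qquad\theta=\frac{\pi\sqrt{2k-1}}{2N_0}.\]
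The function $\psi$ is concave and $\psi(0)=1$.

The function $x(t)=s(t)-\frac12$ is non-increasing on $(0,1)$ and has mean zero. Let $b$ and $-a$ be its limits at $0$ and $1$. Then $L=a+b$ is the normalized area of $\{0<u<1\}$, so $L>0$ and hence $a,b>0$. We claim that for every Borel function $z\colon[-a,b]\to[0,1]$
\begin{equation}\label{eq:1d}
\frac{A}{V\sqrt{2k-1}}\geq\int_0^1\psi(x(t))\sqrt{1-z(x(t))^2}\,dt+\frac1\theta\int_{-a}^bz(x)\,dx .
\end{equation}
To see this, apply Lemma \ref{lem:steiner} with $\zeta=z(x(t))$ on $\{u=t\}$, except that $\zeta=1$ on the countably many level sets of positive area. The first term is estimated by the coarea formula and Proposition \ref{pro:nested}. The second is estimated by changing variables from $t$ to $x$ and using $N\geq N_0$.

Let $q$ be the affine function which agrees with $\psi$ at $-a$ and $b$. Then $0\leq q\leq\psi$ on $[-a,b]$. Put $\delta=1-q(0)\in[0,1]$. Since $x(t)$ has mean zero,
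\begin{equation}\label{eq:chord}
\int_0^1q(x(t))\,dt=1-\delta .
\end{equation}
To prove \eqref{eq:goal} we choose $z$ such that the right side of \eqref{eq:1d} exceeds $1$. The choice depends on whether $L$ is larger than $L_0=\frac98\theta^2$.

\subsubsection{The case $L>L_0$}
We have $\psi(x)\geq j(-|x|)\geq\sqrt{1-2|x|}$, so $1-\psi(x)\leq|x|/(1-|x|)$. Using $ab\leq L^2/4$,
\[\delta\leq\frac{ab}{L}\Big(\frac1{1-a}+\frac1{1-b}\Big)=\frac{ab\,(2-L)}{L\,(1-L+ab)}\leq\frac L{2-L}.\]
Therefore
\[\delta(2-\delta)\leq\frac{L(4-3L)}{(2-L)^2}\leq\tfrac98L<\frac{L^2}{\theta^2}.\]
By \eqref{eq:chord}, the best constant $z$ makes the right side of \eqref{eq:1d} at least $\sqrt{(1-\delta)^2+L^2/\theta^2}>1$.

\subsubsection{The case $L\leq L_0$}
We take $z=\sqrt{1-q^2/\psi^2}$. By \eqref{eq:chord} it suffices to prove
\begin{equation}\label{eq:need}
\int_{-a}^bz\,dx>\theta\delta .
\end{equation}
Define
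\[\lambda=j'(0)=\frac{2k-2}{2k-1},\qquad c_0=\frac{2k^2}{(2k-1)^2},\qquad\Delta=\frac{J_*(\frac12)}{J(\frac12)}-1,\qquad\sigma=\lambda+\frac{\cot r}{J(\frac12)} .\]
Then $(1+\lambda x)^2-j^2=2c_0x^2$ and $j''=-2c_0/j^3$.

The function $\psi$ equals $j$ up to a point $\eta\in(0,\frac12-y_*)$. It equals $1+\Delta-(\sigma-\lambda)x$ on $[\eta,\frac12-y_*]$, and $j(-x)$ afterwards. From $j(x)\leq1+\lambda x$ we get
\[\eta\geq\Delta/\sigma,\qquad\max\psi=\psi(\eta)\leq B:=1+\lambda\Delta/\sigma .\]
The slope of $\psi$ drops at $\eta$ by some $\sigma'\in(0,\sigma]$. Write $\psi=\psi_1+\psi_2$ with $\psi_2=-\sigma'(x-\eta)_+$. Let $e_i\geq0$ be the difference between the concave function $\psi_i$ and its chord over $[-a,b]$, and let $\delta_i=e_i(0)$. Then $\psi-q=e_1+e_2$ and $\delta=\delta_1+\delta_2$.

\emph{The smooth part.} The function $\psi_1$ is $C^1$ and satisfies $0\leq-\psi_1''(x)\leq-j''(-|x|)$. Using $j(-|x|)\geq1-2|x|$, this gives
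\[1+\lambda x-\psi_1(x)\leq1-\lambda|x|-j(-|x|)\leq\frac{c_0x^2}{1-(1+\frac\lambda2)|x|}.\]
Put $\beta=(1+\frac\lambda2)L_0$, which is less than $1$ in all four cases, and $\xi=\max(a,b)/L$. Then
\[0<\delta_1\leq c_0L^2\,\frac{\xi(1-\xi)}{1-\beta\xi}\leq K_1L^2,\qquad K_1:=\frac{c_0}{(1+\sqrt{1-\beta})^2}.\]

\emph{The corner.} If $b\leq\eta$, then $e_2=0$, and we put $E_2=0$ and read $\delta_2^2/E_2$ as $0$. Otherwise $e_2$ is a tent function of height $E_2=\sigma'(a+\eta)(b-\eta)/L\leq\sigma L/4$, and $\delta_2=\sigma'a(b-\eta)/L$. Applying the inequality $X^2Y\leq\frac4{27}(X+Y)^3$ twice gives
\[\frac{\delta_2^2}{E_2L^2}=\frac{\sigma'a^2(b-\eta)}{(a+\eta)L^3}\leq\frac4{27}\,\frac{\sigma a^2}{(a+\eta)^3}\leq\frac{16}{729}\,\frac\sigma\eta\leq\frac{16\,\sigma^2}{729\,\Delta}.\]

Let $E=\delta_1+E_2>0$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:K}
\delta^2\leq E\Big(\delta_1+\frac{\delta_2^2}{E_2}\Big)\leq EKL^2,\qquad K:=K_1+\frac{16\,\sigma^2}{729\,\Delta}.
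\end{equation}
Moreover
\[E/B\leq w:=\big(K_1L_0^2+\sigma L_0/4\big)/B,\]
and $w<1$ by the table below.

\emph{The integral.} Let $e$ be the sum of $e_2$ and of the tent function on $[-a,b]$ with height $\delta_1$ at $0$. It is concave, has mean $E/2$, and satisfies $0\leq e\leq\psi-q$. The function $F(y)=\sqrt{y(2-y)}$ is concave and increasing on $[0,1]$, and $z=F((\psi-q)/\psi)\geq F(e/B)$.

Favard's inequality \cite{F} states that the mean of a concave function of $e$ is at least its mean for a linear function falling from $E$ to $0$. Hence
\[\int_{-a}^bz\,dx\geq L\int_0^1F(\xi E/B)\,d\xi\geq L\sqrt{E/B}\int_0^1\sqrt\xi\sqrt{2-w\xi}\,d\xi\geq\gamma L\sqrt{E/B},\]
where, bounding the concave function $\sqrt{2-w\xi}$ by its chord,
\[\gamma:=\tfrac4{15}\sqrt2+\tfrac25\sqrt{2-w}.\]

In view of \eqref{eq:K}, inequality \eqref{eq:need} follows from $\theta^2KB<\gamma^2$. All these constants are explicit and depend only on the type. Their rounded values are:
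\[
\begin{array}{c|ccccccc|cc}
&\theta^2&\Delta&\sigma&K_1&K&B&w&\theta^2KB&\gamma^2\\\hline
\mathsf P&0.4626&0.05564&1.8214&0.3685&1.6770&1.0204&0.3301&<0.792&>0.799\\
\mathsf T&0.1427&0.01505&1.9262&0.1852&5.5969&1.0067&0.0816&<0.805&>0.867\\
\mathsf O&0.5539&0.16518&2.6208&0.3489&1.2615&1.0573&0.5143&<0.739&>0.747\\
\mathsf I&0.4690&0.28236&3.0208&0.2523&0.9616&1.0894&0.4302&<0.492&>0.771
\end{array}
\]
This proves \eqref{eq:goal}, and with it Proposition \ref{pro:half} and Theorem \ref{thm:main}. \qed

\section{Isoperimetric surfaces of higher genus}\label{sec:ex}

Let $M$ be one of $\mathsf P_{1,2},\mathsf T_1,\mathsf O_1,\mathsf I_1$. Then $\Gamma\subset\mathrm{SU}(2)$ is the quaternion group or the binary tetrahedral, octahedral or icosahedral group. In this section $h$ is the standard Hopf fibration. By Proposition \ref{pro:red}, Theorem \ref{thm:exc} follows once we find a $\Gamma$-invariant set in $\S^3$ of volume $\pi^2$ and perimeter less than $2\pi^2\sqrt{2k-1}$.

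\subsection{A helicoidal competitor}
By Klein \cite{K} there is a $\Gamma$-invariant homogeneous polynomial $Q$ on $\mathbb C^2$ of degree $n=4,6,8,12$ respectively. Its zeros are simple and lie over the vertices of a regular tetrahedron, octahedron, cube or icosahedron. Let $Z\subset\S^2$ be this set of $n$ vertices.

Let $\alpha$ be the unit 1-form on $\S^3$ dual to the circle action, so that $d\alpha$ is the pull-back of half the area form of $\S^2$. Then
\[d\arg Q=n\alpha+h^*\beta_0\]
for a $G$-invariant 1-form $\beta_0$ on $\S^2\setminus Z$. Its differential is $-\frac n2$ times the area form, and its integral over a small circle around a point of $Z$ tends to $2\pi$.

We replace $\beta_0$ by a form whose norm is easier to integrate. The Voronoi cell of a point of $Z$ is a regular spherical polygon, given in polar coordinates by $r\leq R(\phi)$. In each cell put
\[\beta=\tfrac n2\big(\cos r-\cos R(\phi)\big)\,d\phi,\qquad a(\phi)=1-\cos R(\phi).\]
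Then $a\leq\frac23$, and $\int_0^{2\pi}a\,d\phi=4\pi/n$ is the area of the cell. The form $\beta$ vanishes on the cell boundaries, so it is locally Lipschitz on $\S^2\setminus Z$. It is $G$-invariant and has the same differential and the same limiting periods as $\beta_0$. Hence $\beta-\beta_0=d\varphi$ for a $C^1$ function $\varphi$, which is invariant because $G$ is finite.

The map
\[\Theta=\arg Q+\varphi\circ h\colon\S^3\setminus h^{-1}(Z)\to\R/2\pi\Z\]
is $\Gamma$-invariant and satisfies $\Theta(e^{it}x)=\Theta(x)+nt$. So all its level sets are congruent, and $W=\{\cos\Theta>0\}$ has volume $\pi^2$. Up to finitely many circles, $\partial W$ consists of two level sets. In each cell
\[|d\Theta|^2=n^2+4|\beta|^2=n^2\Big(1+\frac{(\cos r-\cos R)^2}{\sin^2r}\Big).\]
The coarea formula and the substitution $1-\cos r=a\xi^2$ give
\begin{equation}\label{eq:comp}
\operatorname{Area}(\partial W)=\frac1\pi\int_{\S^3}|d\Theta|=2\pi n\,\langle\Psi(a)\rangle,\qquad\Psi(a)=2\int_0^1\sqrt{\xi^2+\frac{a(1-\xi^2)^2}{2-a\xi^2}}\,d\xi .
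\end{equation}
Here $\langle\cdot\rangle$ is the mean with respect to the measure $a(\phi)\,d\phi$.

\subsection{Proof of Theorem \ref{thm:exc}}
For $a\leq\frac23$ we have $(2-a\xi^2)^{-1}\leq\frac12+\frac14\xi^2$. The Cauchy--Schwarz inequality with the weight $1-\frac12\xi^2$ gives
\[\Psi(a)^2\leq4\sqrt2\,\log(1+\sqrt2)\Big(\frac7{30}+\frac{83}{315}\,a\Big)<1.164+1.314\,a .\]

Let $\rho$ be the inradius and $\Lambda$ the perimeter of a cell. Along its edges Clairaut's relation reads $\sin^2R\,d\phi=\sin\rho\,ds$. Since $a^2=2a-\sin^2R$, we obtain
\[\langle a\rangle=2-\frac{n\Lambda\sin\rho}{4\pi}.\]
By \eqref{eq:comp} and Jensen's inequality it remains to check that $1.164+1.314\langle a\rangle<\pi^2(2k-1)/n^2$:
\[
\begin{array}{c|cccc|cc}
M&n&\Lambda&\sin^2\rho&\langle a\rangle&1.164+1.314\langle a\rangle&\pi^2(2k-1)/n^2\\\hline
\mathsf P_{1,2}&4&3\arccos(-\frac13)&\frac23&<0.511&<1.836&>1.850\\
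\mathsf T_1&6&4\arccos\frac13&\frac12&<0.338&<1.609&>1.919\\
\mathsf O_1&8&\frac{3\pi}2&\frac13&<0.268&<1.517&>1.696\\
\mathsf I_1&12&5\arccos\frac{\sqrt5}3&\frac{5-\sqrt5}{10}&<0.169&<1.387&>1.576
\end{array}
\]
Thus $\cI(V/2)<\cT(V/2)=\cI_0(V/2)$, and $v_*<V/2$ in Proposition \ref{pro:red}. \qed

\begin{Rem}
The minimizers of Theorem \ref{thm:exc} lift to embedded CMC surfaces in $\S^3$ all of whose components have genus at least 2. There is one for each enclosed volume near $\pi^2$, and it has least area among all surfaces bounding a $\Gamma$-invariant region of that volume. For the binary icosahedral group and volume $\pi^2$ this area is less than $88.9$, whereas the twelve tubes have area $2\pi^2\sqrt{23}>94.6$. We have not identified these surfaces, nor decided between genus 2 and 3 in the quotient.
\end{Rem}

\begin{Rem}
We do not know whether Theorem \ref{thm:main} holds for the remaining nine manifolds $\mathsf P_{1,3}$, $\mathsf P_{2,3}$, $\mathsf P_{3,2}$, $\mathsf T_3$, $\mathsf T_5$, $\mathsf T_7$, $\mathsf T_9$, $\mathsf O_5$, $\mathsf I_7$. By Proposition \ref{pro:red}, each of them is decided by its minimizers of volume $V/2$.
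\end{Rem}

\end{document}
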